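\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{itheorem}{Theorem}
\newtheorem*{icor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{iexample}{Example}
\newcommand{\p}{\refstepcounter{theorem}\par\medskip\noindent\textbf{\thetheorem.}\ }

\newcommand{\R}{\mathbb{R}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\io}{(\infty,\omega)}
\newcommand{\cat}{\mbox{-}\mathrm{cat}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\colim}{colim}

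\title{Manifold diagrams and free $(\infty,\omega)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the $\io$-categories freely generated by cells. The space of $n$-cells with a given boundary is the space of $n$-dimensional manifold diagrams labelled by the generators. This extends the string calculus of Joyal and Street to all dimensions and all homotopy degrees. A similar description holds for presentations with relations, and so for every $(\infty,n)$-category and every pushout of $(\infty,n)$-categories. As an application, the word problem for finitely generated free weak $4$-categories is undecidable, although it is decidable for strict ones in every dimension.
\end{abstract}

\paragraph{Keywords.} $\io$-categories, computads, manifold diagrams, iterated Segal spaces, word problem.

\section*{Introduction}

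The main models of $(\infty,n)$-categories have been compared, and the basic constructions of category theory have been carried over to $\io$-categories, notably in \cite{Lou}. An elementary question has remained without a general answer: if such a category is given by generators and relations, what are its cells? We have two reasons for asking it.

The first is internal to the theory. Gray cylinders, cones, localizations and free adjunctions are all built by attaching cells. The strictification theorems of \cite[\S4.3.3]{Lou} and the pasting theorems of Campion and Chanavat (\cite{Cam}, \cite{Cha}) compute such attachments in cases where the spaces of cells turn out to be sets. In general they are not sets. Attaching a single $n$-cell to a point already produces the configuration spaces of $\R^n$.

The second is that calculations in higher categories are mostly done with pictures. Joyal and Street (\cite{JS}) proved that string diagrams are a sound and complete calculus for monoidal and braided monoidal categories. Pictures of the same kind are drawn in every dimension, with the expectation that they too describe free categories.

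We prove that they do, in every dimension and at the level of spaces.

\subsection*{A brief definition of manifold diagrams}

A \emph{signature} $P$ has a set $P_k$ of generators for every $k\geq 0$. Each $\alpha\in P_k$ comes with a \emph{cone} $c_\alpha:\R^k\to P$. This function is invariant under dilations, takes the value $\alpha$ at the origin, and takes values of lower dimension elsewhere. Its slices $x_k=-1$ and $x_k=1$ are the source and the target of $\alpha$.

A \emph{diagram} is a function $f:\R^n\to P$ which, near any point labelled by $\alpha\in P_k$, has the form
$$f(x)=c_\alpha\big((x_1,\dots,x_k)-z(x_{k+1},\dots,x_n)\big)$$
for a smooth function $z$. A generator of dimension $k$ thus labels a stratum of codimension $k$. This stratum is locally a graph over the last $n-k$ coordinates, so it may braid around other strata but never turns back.

An \emph{$n$-boundary} $e$ is the cone of a possible generator of dimension $n$, with the origin removed. We write $\Diag(e)$ for the space of diagrams that agree with $e$ outside a compact set. The precise definitions are in section \ref{sec:signatures}.

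\begin{iexample}
In dimension $1$ a diagram is a path in a graph. In dimension $2$ it is a plane graph with monotone edges, straight near the vertices. If $P$ consists of one object and one generator of dimension $n$, a diagram in $\R^n$ is a finite set of points. If $P$ has one object and generators in dimensions $2$ and $3$, a diagram in $\R^3$ is a braided graph with monotone edges.
\end{iexample}

\subsection*{Overview of the paper}

\subsubsection*{Preliminaries}

Section \ref{sec:prelim} recalls what we need about iterated Segal spaces and sheaves on manifolds. It ends with a criterion showing that a category of geometric objects is generated by its short arrows.

\subsubsection*{On the side of geometry}

In section \ref{sec:diagrams} we organize the diagrams labelled by $P$ into an $\io$-category $F(P)$. We call an $\io$-category \emph{free} if it is built by attaching globes along their boundaries, in increasing order of dimension.

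\begin{itheorem}[\ref{theo:free} and \ref{theo:all free}]
The $\io$-category $F(P)$ is free, with one generating cell for each element of $P$. Every free $\io$-category is of this form.
\end{itheorem}

\begin{itheorem}[\ref{theo:cells}]
For any $n$-boundary $e$, the space of $n$-cells of $F(P)$ with boundary $e$ is $\Diag(e)$.
\end{itheorem}

Thus, once the generators are interpreted as cells of an $\io$-category, every diagram has a value, and this value varies coherently under isotopy. In the universal case there are no other cells and no other identifications.

The proof is an induction on the dimension. We regard the last coordinate as time and cut a diagram into thin slices. In a thin slice each generator of top dimension acts inside its own small ball. The slice is then recorded by a diagram of one dimension less, for a larger signature.

For one object and one generator, the theorem gives back the description of free $E_n$-monoids by configurations (\cite{May}). On connected components, the low dimensional cases are those of Joyal and Street, and of Hummon and Barrett--Meusburger--Schaumann for Gray categories (\cite{Hum}, \cite{BMS}). Manifold diagrams in all dimensions are due to Dorn and Douglas (\cite{Dor}, \cite{DD}), and a combinatorial version underlies the proof assistant of \cite{RV}. A related stratified approach is developed in \cite{AFR}. The closest work is that of Heidemann (\cite{Hei}), who assembles labelled manifold diagrams into iterated Segal spaces and regards these as the free categories on their labels. What we add is the universal property in the standard $(\infty,1)$-category of $(\infty,n)$-categories, and the fact that every free category arises this way. To our knowledge neither was known for general $n$.

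\subsubsection*{On the side of theory}

Section \ref{sec:presentations} allows relations. A signature presents the $(\infty,n)$-category $\tau^i_nF(P)$, in which the generators of dimension greater than $n$ become relations and higher coherences.

\begin{itheorem}[\ref{theo:relations}]
Let $P$ have dimension at most $N$, and let $e$ be an $n$-boundary with $n\leq N$. The space of $n$-cells of $\tau^i_nF(P)$ with boundary $e$ is the space of germs, along $\R^n\subset\R^N$, of diagrams that agree with $e$ at infinity. For general $P$ one takes the colimit over $N$.
\end{itheorem}

\begin{icor}[\ref{cor:everything}]
Every $(\infty,n)$-category is presented by a signature, and every pushout of $(\infty,n)$-categories is presented by a union of signatures.
\end{icor}

Makkai solved the word problem for free strict $\omega$-categories (\cite{Mak}). Delpeuch and Vicary showed that for free braided monoidal categories it is at least as hard as recognizing the unknot (\cite{DV}). In section \ref{sec:word} we go one dimension higher.

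\begin{itheorem}[\ref{theo:undecidable}]
There is a finite signature $P$ of dimension $4$ such that no algorithm decides whether two parallel composites of its generators are equivalent in $F(P)$.
\end{itheorem}

\subsection*{Notice on methods and scope}

The use of grids and germs to build iterated Segal spaces is taken from the construction of bordism categories (\cite{CS}, \cite{GP}). Cutting into thin slices is a standard device in that subject (\cite{GMTW}, \cite{GP}). Our diagrams are smooth, and rigid near each stratum. We do not compare them with the piecewise linear diagrams of \cite{DD} and \cite{Hei}, and we leave open the word problem in dimension $3$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Iterated Segal spaces}

\p We use the language of $(\infty,1)$-categories and the notation of \cite{Lou}. A \emph{space} is an $\infty$-groupoid, and $\Db_n$ is the $n$-globe. The $(\infty,1)$-category $\io\cat$ is the limit of the $(\infty,n)\cat$ along the functors that discard non invertible cells. The inclusion of $(\infty,n)\cat$ in $\io\cat$ preserves colimits and has a left adjoint $\tau^i_n$. Sequential colimits are computed on spaces of cells (\cite[\S4.2.1]{Lou}).

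An $\io$-category is \emph{free} if it is the colimit of a sequence $\emptyset=C_{-1}\to C_0\to C_1\to\cdots$ in which $C_{n-1}\to C_n$ is a pushout of a coproduct of copies of $\partial\Db_n\to\Db_n$.

\p We denote by $L$ the left adjoint to the inclusion of Segal spaces, not assumed complete, in simplicial spaces. A \emph{Segal equivalence} is a map inverted by $L$. The functor $L$ preserves finite products (\cite[Theorem 7.1]{Rez}). It commutes with filtered colimits, as Segal spaces are closed under them.

\begin{lemma}\label{lem:fibrewise}
The functor $L$ and the geometric realization commute with fibre products over a constant simplicial space $S$.
\end{lemma}
\begin{proof}
A simplicial space over $S$ is a functor from $S$ to simplicial spaces, and it is a Segal space if and only if all its values are. Both functors are therefore computed fibrewise, and both preserve finite products.
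\end{proof}

\p An \emph{$n$-fold Segal space} is a presheaf of spaces $Y$ on $\Delta^n$ that satisfies the Segal condition in each variable, and such that every $Y_{k_1,\dots,k_{j-1},0,\bullet,\dots,\bullet}$ is constant. It is \emph{complete} if every $Y_{k_1,\dots,k_{j-1},\bullet,0,\dots,0}$ is a complete Segal space. The complete ones form $(\infty,n)\cat$ (\cite{BSP}, \cite{Hau}). Every $n$-fold Segal space has a completion, and the map to it is essentially surjective and fully faithful in the iterated sense (\cite[\S1.2]{Lur}). In particular, completion does not change the space of $n$-cells with a given boundary.

\p Let $\square^m$ be the presheaf on $\Delta^m$ represented by $(1,\dots,1)$, and let $\partial\square^m$ be the union of its proper faces. We have
\begin{equation}\label{eq:cube}
\partial\square^m=(\partial\square^{m-1}\boxtimes\Delta^1)\cup(\square^{m-1}\boxtimes\partial\Delta^1),
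\end{equation}
where $\boxtimes$ is the external product. By induction and the constancy conditions, maps from $\partial\square^m\to\square^m$ to an $m$-fold Segal space are the same as maps from $\partial\Db_m\to\Db_m$.

Let $Y$ be an $n$-fold Segal space and $m\leq n$. The space $\Map(\partial\square^m,Y_{\bullet,k})$ does not depend on $k\in\Delta^{n-m}$. For a point $a$ of this space, we let $\Hom_Y(a)_k$ be the fibre over $a$ of
$$Y_{1,\dots,1,k}\to\Map(\partial\square^m,Y_{\bullet,k}).$$
Then $\Hom_Y(a)$ is the $(n-m)$-fold Segal space of $m$-cells with boundary $a$.

\subsection{Sheaves on manifolds}

\p A \emph{sheaf} is a sheaf of sets on the category of smooth manifolds. The \emph{homotopy type} of a sheaf, or more generally of a presheaf of spaces $X$, is
$$\Pi X:=\colim_{[d]\in\Delta^{op}}X\big(\{\textstyle\sum_i u_i=1\}\subset\R^{d+1}\big).$$
A map is a \emph{weak equivalence} if $\Pi$ inverts it. The \emph{stalks} of $X$ are the colimits of its values on the neighbourhoods of $0\in\R^d$, for $d\geq0$. A \emph{concordance} over $B$ is a germ of section along $B\times[0,1]$. We use the following facts.

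\begin{enumerate}
\item[(S1)] The functor $\Pi$ preserves colimits and finite products. A map that is an equivalence on all stalks is a weak equivalence (\cite[\S\S4, 5 and A.5]{ADH}).
\item[(S2)] Let $Y\to X$ be a map of sheaves. Suppose that for every section $x$ over $B$, every closed set $A\subset B$ and every lift $y$ of the germ of $x$ along $A$, some section of $Y$ over $B$ extends $y$ and has image concordant to $x$ relative to $A$. Then the map is a weak equivalence (\cite[Proposition 2.18]{MW}).
\item[(S3)] A map of sheaves has the \emph{lifting property} if every lift of the initial end of a concordance extends to a lift of the concordance. The functor $\Pi$ preserves pullbacks along such a map (\cite[Proposition A.6]{MW}).
\end{enumerate}

In \cite{MW} concordances are stationary near their ends, which can be arranged by reparametrization. By (S2) and partitions of unity, a map is a weak equivalence if lifts exist locally and are closed under convex combinations. We then say that it has \emph{convex fibres}. A deformation retraction given by a natural concordance is also a weak equivalence.

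\subsection{A criterion to be a Segal equivalence}

\begin{prop}\label{prop:criterion}
Let $X$ be a simplicial sheaf whose stalks are nerves of categories. Let $X^{\sh}\subset X$ be a simplicial subsheaf containing $X_0$, whose sections we call short. Suppose that a simplex is short as soon as its long edge is. Suppose also that, for every arrow $\xi$ of a stalk,
\begin{enumerate}
\item the factorizations of $\xi$ form a poset $R_\xi$;
\item for every finite $A\subset R_\xi$, there is a chain $g_0\leq\dots\leq g_r$ from the least to the greatest element of $R_\xi$, whose members are comparable with all elements of $A$ and whose steps $g_i\leq g_{i+1}$ are short.
\end{enumerate}
Then $\Pi X^{\sh}\to\Pi X$ is a Segal equivalence.
\end{prop}
\begin{proof}
We first treat a stalk $N\mathcal E$. It is the colimit of the nerves $NR_\xi$, for $\xi$ in the twisted arrow category of $\mathcal E$. Indeed, the category of occurrences of a simplex $\sigma$ in the various $NR_\xi$ has an initial object, given by the long edge of $\sigma$. The short simplices of $N\mathcal E$ form in the same way the colimit of the short parts $N^{\sh}R_\xi$. Passing to a filtered colimit, it is enough to show that $N^{\sh}A'\subset NA'$ is inner anodyne, where $A'=A\cup\{g_0,\dots,g_r\}$ is as in (2).

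If a chain $\sigma=(a_0<\dots<a_l)$ of $A'$ is not short, some $g_i$ lies strictly between $a_0$ and $a_l$. Let $g(\sigma)$ be the least one. It depends only on the ends of $\sigma$ and is comparable with every $a_j$. The chains that are not short therefore come in pairs $\sigma$, $\sigma\setminus g(\sigma)$, with $g(\sigma)\in\sigma$. Attach these pairs in increasing order of the cardinality of the interval $[a_0,a_l]\subset A'$, and then of $l$. When $\sigma$ is attached, the face opposite to $g(\sigma)$ is missing. Every other face is present, since it spans a smaller interval, or has the same ends, contains $g(\sigma)$ and has lower dimension. So each step fills an inner horn.

Now apply $L$ over each manifold. As $L$ commutes with filtered colimits, $LX^{\sh}\to LX$ is an equivalence on stalks, and so $\Pi LX^{\sh}\simeq\Pi LX$ by (S1). The maps $\Pi X\to\Pi LX$ and $\Pi X^{\sh}\to\Pi LX^{\sh}$ are colimits of Segal equivalences. We conclude by two out of three.
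\end{proof}

\section{The $\io$-category of diagrams}\label{sec:diagrams}

\subsection{Signatures and diagrams}\label{sec:signatures}

For $x\in\R^n$ we write $x_{\leq k}$ for its first $k$ coordinates and $x_{>k}$ for the others. The three notions below are defined together, by induction on the dimension.

\begin{definition}
\begin{enumerate}
\item The only \emph{$0$-boundary} is the empty function. For $k>0$, a \emph{$k$-boundary} is a function $e:\R^k\setminus\{0\}\to P_{<k}$ of the form
$$e(x,t)=\begin{cases}e^-(x/|t|)&\text{if }t<0,\\ e'(x)&\text{if }t=0,\\ e^+(x/t)&\text{if }t>0,\end{cases}$$
where $e'$ is a $(k-1)$-boundary, and $e^-$ and $e^+$ are diagrams on $\R^{k-1}$ that agree with $e'$ outside a compact set. We call $e'$, $e^-$ and $e^+$ the \emph{equator}, the \emph{source} and the \emph{target} of $e$.

\item A \emph{signature} is a graded set $P=\coprod_{k\geq0}P_k$, with a $k$-boundary $e_\alpha$ for each $\alpha\in P_k$. The \emph{cone} $c_\alpha:\R^k\to P_{\leq k}$ extends $e_\alpha$ by $c_\alpha(0)=\alpha$. The signature has \emph{dimension at most $n$} if $P=P_{\leq n}$.

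\item Let $B$ be a manifold and $U\subset B\times\R^n$ an open set. A \emph{diagram} on $U$ is a function $f:U\to P_{\leq n}$ such that every point labelled by $\alpha\in P_k$ has a neighbourhood on which
$$f(b,x)=c_\alpha\big(x_{\leq k}-z(b,x_{>k})\big)$$
for some smooth function $z$ with values in $\R^k$.
\end{enumerate}
\end{definition}

\p \label{par:basic}By induction, boundaries and cones are invariant under dilations. Diagrams are therefore stable under change of base, and under translations and dilations of $\R^n$ that depend smoothly on $b$. A diagram with values in $P_{<n}$ is the same as a diagram of dimension $n-1$ over the base $B\times\R$.

For each boundary $e$ of positive dimension we fix $R_e>0$ such that $e^\pm(x)=e'(x)$ for $|x|\geq R_e$. Then
\begin{equation}\label{eq:vertical}
e(x,t)=e'(x)\qquad\text{whenever }|x|>R_e|t|.
\end{equation}
It follows that $e$ is a diagram: near $t=0$ it is pulled back from $e'$, and elsewhere it is a family of dilates of $e^\pm$. Hence cones are diagrams as well. We write $R_\alpha$ for $R_{e_\alpha}$.

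For an $n$-boundary $e$, we let $\Diag(e)$ be the sheaf of diagrams on $B\times\R^n$ that are equal to $e$ for $|x|$ large, locally uniformly in $b$.

\begin{lemma}\label{lem:discrete}
For a diagram $f$, the set where $f\in P_{<j}$ is open. Its complement meets each slice on which $(b,x_{>j})$ is constant in a discrete set.
\end{lemma}
\begin{proof}
The cone of $\alpha\in P_k$ has values in $P_{\leq k}$, which gives the first assertion. If $k\geq j$, the slice through a point labelled by $\alpha$ is locally a translate of $x\mapsto c_\alpha(x,0,\dots,0)$, with $x\in\R^j$. Away from the origin this is a $j$-boundary, so it has values in $P_{<j}$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Let $Z'\subset Z$ be sheaves on which the shrinking operations $f\mapsto f(b,\mu(b)x)$ act compatibly, for smooth $\mu\geq1$. If every section of $Z$ is locally carried into $Z'$ by a large enough $\mu$, the inclusion is a weak equivalence.
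\end{lemma}
\begin{proof}
Take a section that lies in $Z'$ near a closed set $A$. A partition of unity gives a function $\mu$, equal to $1$ near $A$, that carries it into $Z'$. Apply (S2) to the concordance given by $1+\lambda(\mu-1)$.
\end{proof}

\subsection{Diagrams in a box}

\p Let $P$ be a signature of dimension at most $n$, and let $k=(k_1,\dots,k_n)$. A \emph{grid} of type $k$ over $B$ consists, for each $1\leq j\leq n$, of smooth functions
$$w_j^0\leq\dots\leq w_j^{k_j}\qquad\text{of the variables }(b,x_{>j}).$$
Its \emph{box} $K\subset B\times\R^n$ is defined by the inequalities $w_j^0\leq x_j\leq w_j^{k_j}$, and is proper over $B$. Its \emph{walls of direction $j$} are the subsets of $K$ where $x_j=w_j^i$ for some $i$.

A section of the sheaf $G_n(P)_k$ is the germ along $K$ of a grid and of a diagram $f$, such that \emph{$f$ takes values in $P_{<j}$ on every wall of direction $j$}. Forgetting and repeating walls makes $G_n(P)$ an $n$-fold simplicial sheaf.

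We call $t=x_n$ the \emph{time}. The walls of direction $n$ are given by functions $t_0\leq\dots\leq t_q$ of $b$ alone, and we call them \emph{cuts}. The other walls are the \emph{side walls}. The points of $K$ labelled by $P_n$ are the \emph{vertices}. They lie on no wall, and so form a finite covering of $B$. Away from the times of its vertices, a section of $G_n(P)$ is simply a section of $G_{n-1}(P_{<n})$ over an open subset of $B\times\R$.

\p The \emph{admissible box} of the $0$-boundary is $\R^0$. For $m>0$, an admissible box for an $m$-boundary $e$ is a product $Q=Q'\times[-r,r]$, where $r>0$ and $Q'$ is admissible for $e'$ and contains the ball $|x|\leq4R_er$ in its interior. Admissible boxes exist and form a convex set. By \eqref{eq:vertical} and induction, the faces of $Q$ satisfy the condition on walls. The germ of $e$ along these faces is therefore a map
$$[e]:\partial\square^m\to G_m(P_{<m}),$$
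whose homotopy class does not depend on $Q$. If $e=e_\alpha$, the cone $c_\alpha$ extends it to a map $\square^m\to G_m(P_{\leq m})$.

Fix $e$ and $Q$, with $m\leq n$. For $k\in\Delta^{n-m}$ we let
$$G_n(P;e)_k\subset G_n(P)_{1,\dots,1,k}$$
be the subsheaf where the walls of the first $m$ directions are those of $Q$, and where $f(b,x)=e(x_{\leq m})$ near these walls. For $m=0$ this is $G_n(P)_k$.

\begin{lemma}\label{lem:lifting}
Let $m<n$ and $X=G_n(P;e)_{k,\bullet}$. The restriction $X_q\to X_0$ to the first cut has the lifting property, and $\Pi X$ is a Segal space.
\end{lemma}
\begin{proof}
Let $\xi$ be a section of $X_q$, and consider a concordance of its germ along the first cut. After a translation in time we may assume that this cut stays at $t=0$. No vertex lies on a cut, so the concordance is the germ along $t=0$ of a section $\varphi(b,\lambda,t)$ of $G_{n-1}(P_{<n};e)_k$, with $\varphi(b,0,t)=\xi(b,t)$. Choose $\varepsilon(b)>0$ such that, for $|t|\leq\varepsilon(b)$, this equality holds and $\varphi$ is defined for all $\lambda\in[0,1]$. Let $\psi:\R\to[0,1]$ be equal to $1$ near $0$ and have support in $(-1,1)$. A lift is given by
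$$\varphi\big(b,\lambda\,\psi(t/\varepsilon(b)),t\big)\quad\text{for }|t|\leq\varepsilon(b),\qquad\xi(b,t)\quad\text{elsewhere}.$$
Germs along closed subsets glue, so $X_{q+1}=X_1\times_{X_0}X_q$. The second assertion follows from (S3).
\end{proof}

\subsection{Short diagrams}

Throughout this subsection $m<n$.

\begin{definition}
Consider a section of $G_n(P;e)_{k,q}$, and put $T=t_q-t_0$. For a vertex $p=(y_p,\theta_p)\in\R^{n-1}\times\R$ with label $\alpha$, let $B_p$ be the closed ball of radius $2R_\alpha T$ around $y_p$. The section is \emph{short} if, over every point of the base,
\begin{enumerate}
\item the balls $B_p$ are pairwise disjoint;
\item each tube $B_p\times[t_0,t_q]$ lies in $K$ and meets no side wall;
\item $f(x,t)=c_\alpha(x-y_p,t-\theta_p)$ on a neighbourhood of this tube in $B\times\R^n$.
\end{enumerate}
\end{definition}

\p Shortness is an open condition on the base, and does not depend on the intermediate cuts. It is preserved when $[t_0,t_q]$ shrinks. By (2), it is also preserved when side walls are forgotten or repeated. The short sections therefore form a multisimplicial subsheaf $G_n^{\sh}(P;e)$. It contains all sections without vertices. For $\alpha\in P_n$, the cone $c_\alpha$ in an admissible box is short.

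\begin{lemma}\label{lem:short}
For every $k$, the map $\Pi G^{\sh}_n(P;e)_{k,\bullet}\to\Pi G_n(P;e)_{k,\bullet}$ is a Segal equivalence.
\end{lemma}
\begin{proof}
We apply proposition \ref{prop:criterion}. The stalks are nerves of categories because germs glue. The factorizations of an arrow $\xi$ are the germs of functions $t(b)$ between its two cuts such that $t(0)$ is not the time of a vertex. They are ordered by inequality of germs.

Over $b=0$ there are finitely many vertices. None lies on a wall, and near each of them $\xi$ is a translated cone. So there is $\delta>0$ such that every piece of $\xi$ with $T(0)<\delta$ is short. Given a finite set $A$ of factorizations, take the chain formed by the two cuts and by constants between them, spaced less than $\delta$ apart. Choose these constants different from the times of the vertices and from the values at $0$ of the elements of $A$.
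\end{proof}

\p For $q\geq0$, let $P^{(q)}$ be the signature of dimension at most $n-1$ obtained from $P_{<n}$ by adding, for each $\alpha\in P_n$ and $1\leq i\leq q$, a generator $(\alpha,i)$ of dimension $n-1$. Its boundary is the equator $e'_\alpha$.

Consider a short section, and let $B'_p\subset B_p$ be the closed ball of half the radius. On the shell $B_p\setminus B'_p$, equation \eqref{eq:vertical} gives
\begin{equation}\label{eq:shell}
f(x,t)=e'_\alpha(x-y_p)\qquad\text{for all $t$ near }[t_0,t_q].
\end{equation}
We can therefore define a $P^{(q)}$-diagram $g$ by
$$g(x)=\begin{cases}c_{(\alpha,i)}(x-y_p)&\text{on $B_p$, if $p$ has label $\alpha$ and }t_{i-1}<\theta_p<t_i,\\ f(x,t_0)&\text{outside the balls }B'_p.\end{cases}$$
Together with the side walls at time $t_0$, this gives a map
$$\rho:G_n^{\sh}(P;e)_{k,q}\to G_{n-1}(P^{(q)};e)_k.$$
For fixed $q$, it is natural in $k$.

\begin{lemma}\label{lem:rho}
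The map $\rho$ is a weak equivalence.
\end{lemma}
\begin{proof}
For $\lambda\in[0,1]$, replace $t$ by $t_0+\lambda(t-t_0)$ in the side walls, and in $f$ outside the balls $B'_p$. Leave $f$ unchanged on the balls $B_p$. The two prescriptions agree on the shells by \eqref{eq:shell}. Outside the balls $B'_p$ there is no vertex, so time is a mere parameter there and the result is a diagram. It is still short. This is a deformation retraction onto the subsheaf $E$ of sections whose side walls are independent of time, and whose diagram is independent of time outside the balls $B'_p$.

A section of $E$ is determined by its image $g$ under $\rho$, its cuts $t_0\leq\dots\leq t_q$, and a time $\theta_p$ for each point $y_p$ of $g$ labelled by some $(\alpha,i)$. These data are subject to two conditions.
\begin{itemize}
\item For each such point, $t_{i-1}<\theta_p<t_i$.
\item The balls $B_p$ are disjoint, lie in the box of $g$ and miss its walls, and $g$ is the translated cone near each of them.
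\end{itemize}
Conversely, such data define a section of $E$: take $c_\alpha(x-y_p,t-\theta_p)$ on $B_p$ and $g(x)$ elsewhere. For given $g$, the second condition is an upper bound on $T$, and holds locally for $T$ small. So $E\to G_{n-1}(P^{(q)};e)_k$ has convex fibres.
\end{proof}

\subsection{The universal property}

\begin{prop}\label{prop:segal}
If $P$ has dimension at most $n$, then $\Pi G_n(P)$ is a complete $n$-fold Segal space. Its underlying $(n-1)$-fold Segal space is $\Pi G_{n-1}(P_{<n})$. If $P_n$ is empty, it is constant in the last variable.
\end{prop}
\begin{proof}
We proceed by induction on $n$. For $n=0$ we get the set $P_0$. Let $n>0$, and put $Y=\Pi G_n(P)$ and $Y^{\sh}=\Pi G^{\sh}_n(P)$.

Lemma \ref{lem:rho}, applied to $P_{<n}$, shows that $\Pi G_n(P_{<n})_{k,\bullet}$ is constant with value $\Pi G_{n-1}(P_{<n})_k$. If one of the indices of $(k,q)$ is zero, the box is a wall and has no vertex. This gives the last two assertions and, with the induction hypothesis, all the constancy conditions.

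The Segal condition in the last variable is lemma \ref{lem:lifting}. With lemma \ref{lem:short}, it gives $Y_{k,\bullet}\simeq L(Y^{\sh}_{k,\bullet})$. By lemma \ref{lem:rho} and the induction hypothesis for $P^{(q)}$, the presheaf $Y^{\sh}$ satisfies the Segal condition in each variable $j<n$. This condition involves fibre products over $Y_{k,\bullet}$ with $k_j=0$, which is a constant simplicial space. By lemma \ref{lem:fibrewise}, it passes to $Y$.

Completeness in the first $n-1$ variables is the induction hypothesis. In $Y_{k,\bullet}$ the number of vertices is additive under composition and vanishes on identities, so an invertible arrow has no vertex. The arrows without vertices form $\Pi G_n(P_{<n})_{k,1}\simeq Y_{k,0}$. Hence $Y_{k,\bullet}$ is complete.
\end{proof}

\p For an arbitrary signature $P$, we set $F(P_{\leq n}):=\Pi G_n(P_{\leq n})$. Proposition \ref{prop:segal} provides functors $F(P_{<n})\to F(P_{\leq n})$ that are equivalences on cells of dimension less than $n$. We define $F(P)$ as their colimit in $\io\cat$. Its $n$-cells are those of $F(P_{\leq n})$.

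\begin{theorem}\label{theo:free}
For every signature $P$ and every $n$, the cones of the generators form a cocartesian square
\[\begin{tikzcd}
\coprod_{P_n}\partial\Db_n\arrow[r,"{[e_\alpha]}"]\arrow[d]&F(P_{<n})\arrow[d]\\
\coprod_{P_n}\Db_n\arrow[r,"c_\alpha"']&F(P_{\leq n})
\end{tikzcd}\]
in $\io\cat$. In particular, $F(P)$ is free.
\end{theorem}
\begin{proof}
We may assume that $P=P_{\leq n}$. Choose any admissible boxes for the generators in $P_n$, and form the pushout of presheaves of spaces on $\Delta^n$
$$A:=\Pi G_n(P_{<n})\coprod_{\coprod_{P_n}\partial\square^n}\ \coprod_{P_n}\square^n.$$
We show by induction on $n$, for all signatures and all choices of boxes, that $A\to\Pi G_n(P)$ induces an equivalence on maps into any $n$-fold Segal space $Y$. This implies the theorem, by proposition \ref{prop:segal}. The case $n=0$ is clear.

For $n>0$, the map factors through $\Pi G_n^{\sh}(P)$. By lemma \ref{lem:short} it is enough to consider $A\to\Pi G^{\sh}_n(P)$. The space of maps from a presheaf $Z$ to $Y$ is a limit of the spaces $\Map(Z_{\bullet,q},Y_{\bullet,q'})$, and each $Y_{\bullet,q'}$ is an $(n-1)$-fold Segal space. So it is enough to show, for each $q$, that
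$$A_{\bullet,q}\to\Pi G_n^{\sh}(P)_{\bullet,q}$$
induces an equivalence on maps into $(n-1)$-fold Segal spaces.

By \eqref{eq:cube}, $A_{\bullet,q}$ is obtained from $\Pi G_n(P_{<n})_{\bullet,q}$ by attaching one copy of $\square^{n-1}$ along its boundary for each $\alpha\in P_n$ and each non constant map $[q]\to[1]$. There are $q$ such maps. If $Q'\times[-r,r]$ is the box of $\alpha$, the $i$-th of them gives the cone $c_\alpha$ with cuts
$$t_0=\dots=t_{i-1}=-r,\qquad t_i=\dots=t_q=r.$$
The map $\rho$ sends this section to the cone of $(\alpha,i)$ in the admissible box $Q'$. By lemma \ref{lem:rho}, our map is thus equivalent to
$$\Pi G_{n-1}(P_{<n})\coprod_{\coprod\partial\square^{n-1}}\ \coprod\square^{n-1}\longrightarrow\Pi G_{n-1}(P^{(q)}),$$
where the coproducts run over the generators $(\alpha,i)$.

By the induction hypothesis, $\Pi G_{n-1}(P_{<n})$ is obtained from $\Pi G_{n-1}(P_{<n-1})$ by attaching the cells of $P_{n-1}$, as far as maps into $(n-1)$-fold Segal spaces are concerned. In the same sense, $\Pi G_{n-1}(P^{(q)})$ is obtained from it by attaching these cells and the $(\alpha,i)$. The claim follows by cancellation of pushouts.
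\end{proof}

\subsection{Formula for the spaces of cells}

\p Let $P$ have dimension at most $n$, and let $e$ be an $m$-boundary with $m\leq n$ and with a chosen admissible box. The restriction of a section of $G_n(P;e)_k$ to the faces of $\square^m$ depends only on its grid of type $k$. The sheaf of germs of such grids is $G_{n-m}(\{*\})_k$, where $*$ has dimension $0$, and it is contractible by proposition \ref{prop:segal}. We thus obtain a comparison map
$$\gamma:\Pi G_n(P;e)\to\Hom_{F(P)}([e]).$$

\begin{prop}\label{prop:relative}
The map $\gamma$ is an equivalence. When $m=n$, the inclusion $G_n(P;e)\subset\Diag(e)$, given by extending by $e$, is a weak equivalence.
\end{prop}
\begin{proof}
The second assertion follows from lemma \ref{lem:shrink}. We prove the first by induction on $n$, the case $n=0$ being trivial.

Suppose that $m<n$, and fix all the simplicial variables but the last. The source of $\gamma$ is the Segal space generated by its short part, by lemmas \ref{lem:lifting} and \ref{lem:short}. The same holds for the target by lemma \ref{lem:fibrewise}, since it is a fibre of a map from $\Pi G_n(P)_{1,\dots,1,k,\bullet}$ to a constant simplicial space. In degree $q$, lemma \ref{lem:rho} identifies the map between the short parts with the map $\gamma$ of $P^{(q)}$ and $e$, in dimension $n-1$. It is an equivalence by the induction hypothesis.

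Suppose now that $m=n$, with box $Q'\times[-r,r]$. The space $\Hom([e])$ is a fibre of
$$\Hom([e'])_1\to\Hom([e'])_0\times\Hom([e'])_0.$$
By the previous case we may replace $\Hom([e'])$ by $\Pi G_n(P;e')$. Define $D_q$ like $G_n(P;e')_q$, but with $Q'$ replaced by $\R^{n-1}$ and with diagrams equal to $e'$ for $|x_{\leq n-1}|$ large. The inclusion $G_n(P;e')_q\subset D_q$ is a weak equivalence by lemma \ref{lem:shrink}, where shrinking also rescales the cuts.

Let $D_1^r\subset D_1$ be the subsheaf where $t_0=-r$ and $t_1=r$, and let $D_0^{\pm r}\subset D_0$ be the subsheaves where $t_0=\pm r$. These inclusions are weak equivalences. For $D_0$ one translates in time. For $D_1$ one first makes $t_0<t_1$ by slightly increasing $t_1$, and then a unique combination of a translation in time and a dilation brings the cuts to $-r$ and $r$.

The formula in lemma \ref{lem:lifting}, applied at both cuts, shows that $D_1^r\to D_0^{-r}\times D_0^r$ has the lifting property. By (S3), $\Hom([e])$ is the homotopy type of its fibre over the germs of $e$. This fibre is the subsheaf of $\Diag(e)$ of diagrams equal to $e$ near $\{|t|\geq r\}$. It contains $G_n(P;e)$, and this inclusion is a weak equivalence by lemma \ref{lem:shrink}.
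\end{proof}

\begin{theorem}\label{theo:cells}
Let $P$ be a signature and $e$ an $n$-boundary. The space of $n$-cells of $F(P)$ with boundary $[e]$ is $\Pi\Diag(e)$. Every map $\partial\Db_n\to F(P)$ is equivalent to $[e]$ for some $n$-boundary $e$.
\end{theorem}
\begin{proof}
The first assertion is the case $m=n$ of proposition \ref{prop:relative}, applied to $P_{\leq n}$. We prove the second by induction on $n$. A map from $\partial\Db_n$ consists of a map from $\partial\Db_{n-1}$, which we may take to be $[e']$, and two $(n-1)$-cells with this boundary. By the first assertion these are represented by diagrams $e^-$ and $e^+$ in $\Diag(e')$. Let $e$ be the $n$-boundary with equator $e'$, source $e^-$ and target $e^+$. The two faces of $[e]$ in the last direction are dilates of $e^-$ and $e^+$, so $[e]$ is equivalent to the given map.
\end{proof}

\begin{theorem}\label{theo:all free}
Every free $\io$-category is equivalent to $F(P)$, for a signature $P$ whose generators correspond to its generating cells.
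\end{theorem}
\begin{proof}
Let $C=\colim_nC_n$ be free, and suppose that $C_{n-1}\simeq F(P_{<n})$. By theorem \ref{theo:cells}, the attaching map of each generating $n$-cell $\alpha$ is equivalent to $[e_\alpha]$ for some $n$-boundary $e_\alpha$. This defines $P_n$, and theorem \ref{theo:free} extends the equivalence to $C_n\simeq F(P_{\leq n})$.
\end{proof}

\section{Presentations}\label{sec:presentations}

\subsection{Formula for the intelligent truncation}

\p Let $e$ be an $n$-boundary and $N\geq n$. We denote by $\Diag_N(e)$ the sheaf of germs, along $\R^n\times\{0\}\subset\R^N$, of diagrams that are equal to $e(x_{\leq n})$ for $|x_{\leq n}|$ large. Generators of any dimension up to $N$ may occur in such a germ. Pulling back along the projection $\R^{N+1}\to\R^N$ gives maps $\Diag_N(e)\to\Diag_{N+1}(e)$.

\begin{theorem}\label{theo:relations}
If $P$ has dimension at most $N$, the space of $n$-cells of $\tau^i_nF(P)$ with boundary $[e]$ is $\Pi\Diag_N(e)$. For an arbitrary signature it is $\colim_N\Pi\Diag_N(e)$. Every map $\partial\Db_n\to\tau^i_nF(P)$ is equivalent to some $[e]$.
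\end{theorem}

\p Suppose that $P$ has dimension at most $N$. For $n\leq m\leq N$ and $k\in\Delta^{m-n}$, we define a sheaf $Z^m_k$ in the same way as $G_N(P;e)$, with two changes: there are walls only in the directions $j\leq m$, and germs are taken along the part of the box where $x_{>m}=0$. Thus $Z^N=G_N(P;e)$. The sheaf $Z^n$ is weakly equivalent to $\Diag_N(e)$ by lemma \ref{lem:shrink}.

\begin{lemma}\label{lem:realization}
For $n<m\leq N$, the geometric realization of $\Pi Z^m_{k,\bullet}$ is equivalent to $\Pi Z^{m-1}_k$, naturally in $k\in\Delta^{m-1-n}$.
\end{lemma}
\begin{proof}
Write $w^0\leq\dots\leq w^q$ for the walls of direction $m$. Let $Y_q$ be the sheaf defined like $Z^m_{k,q}$, but with an additional function $u:B\to\R$. The diagram and the other walls are now given as germs over the smallest interval of values of $x_m$ that contains $u(b)$, $w^0(b,0)$ and $w^q(b,0)$. Restriction, followed in the second case by a translation, gives maps
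$$Z^m_{k,\bullet}\longleftarrow Y_\bullet\longrightarrow\R\times Z^{m-1}_k,$$
where the second one records $u$ and the germ at $x_m=u$. The first is a weak equivalence in each degree, by sliding $u$ linearly to $w^0(b,0)$. By (S1), it remains to show that the fibre $Y^\xi$ of the second over any element $\xi$ of a stalk is a weakly contractible simplicial set.

Let $\Lambda\subset Y^\xi$ be a finite simplicial subset, and choose a representative of $\xi$. Take a constant $c>u(0)$ so close to $u(0)$ that the following hold.
\begin{itemize}
\item No wall of direction $m$ occurring in $\Lambda$ has its value at the origin in $(u(0),c]$.
\item Each simplex of $\Lambda$ agrees with the representative over the part of $[u(0),c]$ on which it is given.
\end{itemize}
By lemma \ref{lem:discrete}, we can also ask that $x_m=c$ satisfy the condition on walls. Then $c$ is comparable with all the walls occurring in $\Lambda$. It can be inserted in every simplex, compatibly with faces, after extending by the representative if necessary. The inequalities
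$$w\ \geq\ \min(w,c)\ \leq\ c$$
give simplicial homotopies from the inclusion $\Lambda\to Y^\xi$ to a constant map. The same construction shows that $Y^\xi$ is not empty.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:relations}]
Let $P$ have dimension at most $N$. Geometric realization in the last variable is left adjoint to the inclusion of the presheaves that are constant in this variable. By lemma \ref{lem:fibrewise}, it sends $m$-fold Segal spaces to $(m-1)$-fold Segal spaces, and commutes with $\Hom([e])$ when $m>n$. So $\tau^i_nF(P)$ is the completion of the realization of $\Pi G_N(P)$ in its last $N-n$ variables.

Completion does not change the space of $n$-cells with boundary $[e]$. This space is therefore the realization of $\Hom_{F(P)}([e])$, which is $\Pi Z^N$ by proposition \ref{prop:relative}. Applying lemma \ref{lem:realization} $N-n$ times, we get $\Pi Z^n\simeq\Pi\Diag_N(e)$.

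The realization does not change the cells of dimension less than $n$, and completion is essentially surjective on them. With theorem \ref{theo:cells}, this gives the last assertion.

All these constructions are compatible with pullback along $\R^{N+1}\to\R^N$. The general case follows, as $\tau^i_nF(P)=\colim_N\tau^i_nF(P_{\leq N})$ and spaces of cells commute with sequential colimits.
\end{proof}

\begin{remark}
On connected components, two diagrams of $\Diag(e)$ give the same cell of $\tau^i_nF(P)$ exactly when they are joined by a zigzag of diagrams of dimension $n+1$. By lemma \ref{lem:short}, these are composites of isotopies and of rewritings of the source of a relation into its target inside small balls. At the other extreme, $\tau^i_0F(P)$ is a CW complex with one cell for each generator, and the theorem is a form of the Pontryagin--Thom construction.
\end{remark}

\subsection{Arbitrary $(\infty,n)$-categories and their pushouts}

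\p A functor is \emph{$\infty$-surjective} if it has the right lifting property, up to homotopy, against every $\partial\Db_k\to\Db_k$. Each $\tau^i_n$ sends $\infty$-surjective functors to equivalences. This is contained in the main theorem of \cite{ORW}, and was obtained independently in \cite{GH}. We use it only in the next corollary.

\begin{cor}\label{cor:everything}
Every $(\infty,n)$-category is equivalent to $\tau^i_nF(P)$ for some signature $P$. Every span of $(\infty,n)$-categories $C\leftarrow A\to D$ is presented by inclusions of signatures $P_C\supset P_A\subset P_D$, and its pushout is then $\tau^i_nF(P_C\cup_{P_A}P_D)$.
\end{cor}
\begin{proof}
Let $P'$ be a signature and $F(P')\to C$ a functor. We enlarge $P'$ to a signature $P$, one dimension at a time. In dimension $k$, we add a generator for each $k$-boundary $e$ over $P_{<k}$ and each homotopy class of $k$-cells of $C$ whose boundary is the image of $[e]$. Theorem \ref{theo:free} extends the functor over the new generators. By theorem \ref{theo:cells}, the resulting functor $F(P)\to C$ is $\infty$-surjective. So $\tau^i_nF(P)\simeq C$.

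Starting from the empty signature gives the first assertion. For the second, construct $P_A$ in this way, and then enlarge it for the functors to $C$ and to $D$. By theorem \ref{theo:free}, $F(P_C\cup_{P_A}P_D)$ is the pushout of $F(P_C)\leftarrow F(P_A)\to F(P_D)$, and $\tau^i_n$ preserves pushouts.
\end{proof}

\section{The word problem}\label{sec:word}

\subsection{A signature built from braids}

\begin{theorem}\label{theo:undecidable}
There is a finite signature $P$, with generators in dimensions $0$, $2$ and $4$, such that no algorithm decides whether two parallel $4$-cells of $F(P)$, given as composites of generators and braidings, are equivalent.
\end{theorem}

The example is close in spirit to the undecidability of Hurwitz equivalence, proved by Liberman and Teicher (\cite{LT}), and rests on the same theorem of Mihailova.

\p Mihailova (\cite{Mih}) found a finitely generated subgroup of a product of two free groups of rank two for which membership is undecidable. The braid group $B_3$ contains a free group of rank two, and $B_6$ contains $B_3\times B_3$. So there are $g_1,\dots,g_r\in B_6$, with $r\geq1$, such that membership in $H:=\langle g_1,\dots,g_r\rangle$ is undecidable. We put $g_0:=1$.

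\p Let $P_0$ and $P_2$ have one element each, and let $P_1$ and $P_3$ be empty. A diagram of dimension $2$ is a finite subset of the plane. Fix a configuration $\sigma\in\Conf_6(\R^2)$ of six points. This configuration space is aspherical with fundamental group $B_6$. Since $P_3$ is empty, the $3$-cells $\sigma\to\sigma$ form its loop space, which is the discrete group $B_6$. We let $P_4$ consist of generators
$$\alpha_i:1\to g_i,\qquad 0\leq i\leq r,$$
whose sources and targets are diagrams representing these braids.

Let $M$ be the homotopy category of the $(\infty,1)$-category of $3$-cells $\sigma\to\sigma$ in $F(P)$. It is monoidal for the composition of $3$-cells, which we write $\otimes$, and its maximal subgroupoid is the discrete group $B_6$. For $s\in\Hom_M(1,1)$ and $h\in B_6$, we put
$${}^hs:=id_h\otimes s\otimes id_{h^{-1}},\qquad a_h:=(\alpha_1\otimes\dots\otimes\alpha_r)\circ{}^h\alpha_0.$$
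The $4$-cells $a_h:1\to g_1\cdots g_r$ are all parallel, and an expression for $a_h$ can be written down from a word for $h$.

\begin{lemma}\label{lem:if}
If $h\in H$, then $a_h=a_1$ in $M$.
\end{lemma}
\begin{proof}
For $s\in\Hom_M(1,1)$, the interchange law gives
$$\alpha_i\circ s=(id_{g_i}\otimes s)\circ\alpha_i=({}^{g_i}s\otimes id_{g_i})\circ\alpha_i=\alpha_i\circ{}^{g_i}s.$$
It also shows that precomposing $\alpha_1\otimes\dots\otimes\alpha_r$ with $s$ amounts to precomposing any one factor with $s$. Hence $a_h=a_{g_ih}$ for all $i$ and $h$.
\end{proof}

\subsection{Holonomy of diagrams}

\p Consider a diagram $f$ in $G_4(P)_{1,1,1,1}$ whose walls of direction $3$ carry six strands. Project its box to the rectangle of the coordinates $(x_3,x_4)$. No strand crosses a wall of direction $1$ or $2$. So over the complement of the images of the vertices, which is connected, each slice of $f$ is a configuration of six points. The cone at a vertex already accounts for six points in each nearby slice, so distinct vertices have distinct images. We obtain a map from the punctured rectangle to $\Conf_6(\R^2)$.

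On a short horizontal segment to the left of a puncture, the slices are translates of dilates of $\sigma$. Such configurations form a contractible subspace of $\Conf_6(\R^2)$. A path between two punctures that begins and ends with such segments therefore has a holonomy in $B_6$.

Suppose that $f$ has exactly one vertex labelled $\alpha_1$ and exactly one labelled $\alpha_0$. We let $\Hol(f)\subset B_6$ be the set of holonomies of all such paths from the first to the second. In a family of diagrams, the punctured rectangle moves by an isotopy and the map to $\Conf_6(\R^2)$ by a homotopy. So $\Hol(f)$ depends only on the component of $f$ in the space of $4$-cells of $F(P)$.

\begin{lemma}\label{lem:only if}
We have $\Hol(a_h)=Hh$.
\end{lemma}
\begin{proof}
The cell $a_h$ is represented by a diagram with two rows. The lower row contains the vertex $\alpha_0$, with the braid $h$ on its left and $h^{-1}$ on its right. The upper row contains $\alpha_1,\dots,\alpha_r$ side by side. The level between the rows carries the trivial braid.

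Consider the path that goes from $\alpha_1$ to the left wall, down this wall, and then to $\alpha_0$. Its holonomy is $h$. Every other path is obtained, up to homotopy, by inserting a loop at the left wall. The group of such loops is generated by a loop around $\alpha_0$, with trivial holonomy, and by loops around the $\alpha_i$ reached along the middle level, with holonomies $g_i^{\pm1}$. The holonomies of loops thus form the subgroup $H$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:undecidable}]
By lemmas \ref{lem:if} and \ref{lem:only if}, the cells $a_h$ and $a_1$ are equivalent if and only if $h\in H$. An algorithm for the word problem would therefore decide membership in $H$.
\end{proof}

\end{document}
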